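\documentclass{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Torsion Fields of Drinfeld Modules and\\
Linear-Size Reductions to the Minimum Distance Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
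\maketitle

\begin{abstract}
The minimum distance of a linear code of length $N$ over a fixed finite field can be computed in time $2^{O(N)}$. It is NP-hard to approximate, but the known deterministic reductions enlarge the instance polynomially. A matching exponential lower bound for approximation has been stated under a non-uniform gap version of the Exponential Time Hypothesis (ETH), for an unspecified constant factor. We prove this lower bound under ETH itself, for every finite field and every factor $\gamma<2$. More precisely, we give a deterministic polynomial-time reduction from 3SAT with $m$ clauses to the $\gamma$-approximate minimum distance problem in length $O(m)$. The same method reduces exact decoding in length $n$ to this problem in length $O(n)$. Hence, with no hypothesis at all, approximating the minimum distance within $\gamma$ takes subexponential time if and only if exact decoding does. Our reduction needs algebraic geometric codes whose divisors have much smaller degree than the Riemann-Roch theorem can provide. We obtain them from reciprocals of torsion points of a Drinfeld module.
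\end{abstract}

\section{Introduction}

The minimum distance $d(C)$ is the basic measure of the quality of a linear code $C\subset\F_q^N$, and the difficulty of determining it has occupied coding theorists and complexity theorists for a long time. For a real number $\gamma\ge1$, the problem $\gamma$-$\mathrm{GapMDP}_q$ asks, given a generator matrix of $C$ and an integer $d$, to distinguish between
\[
d(C)\le d\qquad\text{and}\qquad d(C)>\gamma d .
\]
Vardy~\cite{Var97} proved that the exact problem is NP-hard. Dumer, Micciancio and Sudan~\cite{DMS03} proved hardness for every constant $\gamma$ under randomized reductions, and Cheng and Wan~\cite{CW12} removed the randomness. Simpler deterministic reductions appear in~\cite{AK14,Mic14,BGR25}. Very recently, Hair and Sahai~\cite{HS26} reached the factor $N^{1-\epsilon}$.

These results do not determine the running time that the problem requires. Exhaustive search takes time $2^{O(N)}$. The Exponential Time Hypothesis (ETH) asserts, in the form given by the sparsification lemma~\cite{IPZ01}, that for some $\delta>0$ no deterministic algorithm solves 3SAT with $m$ clauses in time $O(2^{\delta m})$. To deduce from it that exhaustive search is optimal up to the constant in the exponent, one wants a reduction with $N=O(m)$. The reductions above have polynomial blow-up. Those of~\cite{AK14,Mic14,BGR25}, for instance, pass through the tensor square of a code.

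The closest earlier results are the following. Stephens-Davidowitz and Vaikuntanathan~\cite{SV19} proved exponential lower bounds, in terms of the dimension, for the exact problem under the strong version of ETH. They did the same for \emph{some} factor $\gamma>1$ under \emph{non-uniform Gap-ETH}, using the codes with exponentially many light vectors of Ashikhmin, Barg and Vl\u{a}du\c{t}~\cite{ABV01}. This stronger hypothesis is still in use; see~\cite{Kap26}. Bitansky, Harsha, Ishai, Rothblum and Wu~\cite{BHIRW24} used the multiplication property of algebraic geometric codes to show that ETH itself implies exponential hardness of approximating the \emph{nearest codeword} problem within a constant factor. That problem is inhomogeneous. The usual passage from it to the minimum distance problem needs a ``locally dense'' code, and the explicit ones in~\cite{CW12,Mic14} have superlinear length.

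In this paper we give a deterministic reduction of linear size directly. We present three applications. First, for every $q$ and every $\gamma<2$, ETH implies that $\gamma$-$\mathrm{GapMDP}_q$ requires time $2^{\Omega(N)}$. No gap assumption, randomness or advice is involved. Second, exact decoding reduces to $\gamma$-$\mathrm{GapMDP}_q$ with a constant-factor increase in length. This statement does not depend on the truth of ETH. Third, in characteristic $2$ the nearest codeword problem is exponentially hard under ETH for every factor below $3$. We do not obtain factors $\gamma\ge2$ for the minimum distance in linear size; see Remark~\ref{rem:two}.

As in Austrin and Khot~\cite{AK14} and Bhattiprolu, Guruswami and Ren~\cite{BGR25}, a solution of a quadratic system is encoded by a tensor of rank one, and all other tensors are shown to be heavier. To keep the length linear, we form tensors only within each symbol of an algebraic geometric code over a fixed extension $\F_Q$ of the prime field $\F_p$. Polynomials of degree $t$ over $\F_p$ then become products of $t$ Frobenius twists of codewords, as in Randriambololona's work on the case $t=2$~\cite{Ran13}. To control these products we need a curve with $n$ rational places and a divisor of degree much smaller than $n/Q^{1-1/t}$ that has $\Omega(n)$ independent sections. The Riemann-Roch theorem supplies sections only when the degree reaches the genus. By the Drinfeld-Vl\u{a}du\c{t} bound~\cite{VD83}, the genus is asymptotically at least $n/\sqrt Q$. So we need very special divisors.

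We find them in the torsion fields of a Drinfeld module of large rank. Modules of this shape underlie the towers of Bassa, Beelen, Garcia and Stichtenoth~\cite{BBGS15}; see also Gekeler~\cite{Gek19}. Our functions are products of reciprocals of torsion points. Such products, and their freeness over the group algebra of a $p$-group, occur in the work of Pink and Schieder~\cite{PS14} and of Pink~\cite{Pin21} on Drinfeld modular forms. We prove directly all that we need about them.

The paper is organized as follows. The main results are Theorem~\ref{thm:system} (the reduction), Theorem~\ref{thm:mdp} (exponential hardness of approximating the minimum distance) and Theorem~\ref{thm:exact} (the reduction from exact decoding). Section~\ref{sec:slope} constructs the function fields and their codes. Section~\ref{sec:product} introduces product systems of equations and turns them into codes with a gap. Sections~\ref{sec:mdp}, \ref{sec:exact} and~\ref{sec:ncp} contain the applications.

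\section{Functions of Small Slope}\label{sec:slope}

\subsection{Preliminaries}

We refer to~\cite{Sti09} for the basic theory of function fields. The following notation is used throughout.
\begin{itemize}
\item $p$ is a prime, $\ell>1$ is a power of $p$, and $r\ge2$ is an integer;
\item $Q=\ell^r=p^e$ and $L=\ell^{r-1}$;
\item $K=\F_Q(z)$ is the rational function field;
\item $\nu_P$ is the valuation at a place $P$;
\item $\wt(c)$ is the Hamming weight of a vector $c$, and the zero code has minimum distance $\infty$;
\item $a*a'$ is the coordinatewise product of two vectors, and powers of vectors are also taken coordinatewise.
\end{itemize}

\begin{definition}
Let $F/K$ be a finite extension and let $\theta\ge0$ be real. A function $f\in F$ has \emph{slope at most $\theta$} if
\[
\nu_P(f)\ge\theta\cdot\min\{0,\nu_P(z)\}
\]
for every place $P$ of $F$. These functions form an $\F_Q$-vector space $\cL_F(\theta)$.
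\end{definition}

The condition does not change when $F$ is enlarged, and $\cL_F(\theta)\cL_F(\theta')\subset\cL_F(\theta+\theta')$.

\begin{lemma}\label{lem:zeros}
Suppose the zero of $z$ splits completely in an extension $E/K$ of degree $n$. Then a nonzero $f\in\cL_E(\theta)$ vanishes at no more than $\theta n$ of the $n$ places above it.
\end{lemma}

\begin{proof}
The pole divisor of $z$ in $E$ has degree $n$. Hence the pole divisor of $f$, and so also its zero divisor, has degree at most $\theta n$.
\end{proof}

\subsection{Interpolation and Twisted Products}

The main result of this section says that functions of slope about $r/Q^{1-1/r}$ can take arbitrary values on a positive proportion of the places above $z=0$.

\begin{theorem}\label{thm:tower}
Fix $\ell$ and $r$. For every $k\ge1$ there is an extension $E/K$ of degree $n$, where $k\le n\le Q^{2r}k$, with the following properties.
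\begin{enumerate}
\item[{\rm (i)}] The zero of $z$ splits completely in $E$, into places $P_1,\dots,P_n$.
\item[{\rm (ii)}] There are $f_1,\dots,f_k\in\cL_E\big(r/(L-1)\big)$ with $f_i(P_j)=\delta_{ij}$ for $1\le i,j\le k$.
\item[{\rm (iii)}] The $k\times n$ matrix $(f_i(P_j))$ can be computed deterministically in time polynomial in $k$.
\end{enumerate}
\end{theorem}

The later sections use this only through the following property of codes.

\begin{definition}
Let $A\subset\F_Q^n$ be a linear code. For integers $i_1,\dots,i_j\ge0$, the \emph{twisted product} $A[i_1,\dots,i_j]$ is the $\F_Q$-span of the vectors
\[
a_1^{p^{i_1}}*\cdots*a_j^{p^{i_j}},\qquad a_1,\dots,a_j\in A .
\]
For $j=0$ it is the space of constant vectors. We call $A$ \emph{$(t,\theta)$-good} if, for $0\le j\le t$, every nonzero vector in every twisted product with $j$ factors has at most $\theta n$ zero coordinates.
\end{definition}

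\begin{theorem}\label{thm:codes}
For every prime $p$, integer $t\ge1$ and real $\theta>0$ there are a field size $Q=p^e$ with $e\ge2$ and a constant $c$ with the following property. Given $k$, one can construct in deterministic time polynomial in $k$ a $(t,\theta)$-good code $A\subset\F_Q^n$, with $n\le ck$, whose projection onto the first $k$ coordinates is bijective.
\end{theorem}

\subsection{Proof of Theorems~\ref{thm:tower} and~\ref{thm:codes}}

Consider the $\F_\ell$-linear polynomial
\[
\phi(X)=X-zX^{L}-X^{Q}\in K[X].
\]
Its $m$-fold iterate $\phi^m$ has coefficients in $\F_p[z]$, degree $Q^m$, leading coefficient $\pm1$ and derivative $1$. Let $\Lambda_m$ be its set of roots in a separable closure of $K$. This is a module over $R_m=\F_\ell[T]/(T^m)$, with $T$ acting as $\phi$. Since $|\Lambda_1|=\ell^r$ and $|\Lambda_m|=\ell^{rm}$, it is free of rank $r$. In particular $T\Lambda_m=\Lambda_{m-1}$. Put
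\[
F_m=K(\Lambda_m),\qquad G_m=\Gal(F_m/K),\qquad \Gamma_m=\mathrm{Aut}_{R_m}(\Lambda_m).
\]
Then $G_m$ is a subgroup of $\Gamma_m$, and $|\Gamma_m|\le Q^{rm}$.

\begin{lemma}\label{lem:recip}
If $0\ne\lambda\in\Lambda_m$, then $1/\lambda$ has slope at most $1/(L-1)$, and $\lambda$ has slope at most $1$.
\end{lemma}

\begin{proof}
Let $\nu$ be the valuation at a place of $F_m$. Suppose that $\nu(\lambda)>0$ and $\nu(z)+(L-1)\nu(\lambda)>0$. Then the term $X$ of $\phi$ has strictly the smallest valuation at $\lambda$, so $\nu(\phi(\lambda))=\nu(\lambda)$. Iterating contradicts $\phi^m(\lambda)=0$. This proves the first claim.

Similarly, if $\nu(\lambda)<\min\{0,\nu(z)\}$, then the term $X^Q$ has strictly the smallest valuation. So $\nu(\phi(\lambda))=Q\nu(\lambda)<\nu(\lambda)$, and iterating gives a contradiction again.
\end{proof}

Fix a place $\fP$ of $F_m$ above $z=0$, and denote reduction modulo $\fP$ by a bar. The reduction of $\phi^m$ is separable of degree $Q^m$. Therefore $z=0$ is unramified in $F_m$, and reduction is injective on $\Lambda_m$. For $\lambda\in\Lambda_m$ we have
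\[
\overline{\lambda}^{\,Q}=\overline{\lambda-\phi(\lambda)} .
\]
So the Frobenius element of $\fP$ is the scalar $\zeta=1-T$, which is central in $\Gamma_m$. Its order $s_m$ is the least power of $p$ that is at least $m$; thus $s_m\le pm$.

Let $E_m$ be the fixed field of $\zeta$, and put $n_m=[E_m:K]=|G_m|/s_m$. Every place above $z=0$ has decomposition group $\langle\zeta\rangle$, so $z=0$ splits completely in $E_m$. The places of $E_m$ above it correspond to the cosets $\sigma\langle\zeta\rangle$ in $G_m$. The value of a function $f$ at the place of $\sigma\langle\zeta\rangle$ is $\overline{\sigma(f)}\in\F_Q$.

Fix a basis $\lambda_1,\dots,\lambda_r$ of $\Lambda_m$. For $\tau\in\Gamma_m$ define
\begin{equation}\label{eq:h}
h_\tau=\frac1{\tau(\lambda_1)\cdots\tau(\lambda_r)},\qquad
g_\tau=\sum_{j=0}^{s_m-1}h_{\zeta^j\tau}.
\end{equation}
We have $\sigma(h_\tau)=h_{\sigma\tau}$ for $\sigma\in G_m$. Hence $g_\tau$ lies in $E_m$. By Lemma~\ref{lem:recip} it has slope at most $r/(L-1)$.

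\begin{lemma}\label{lem:rank}
The matrix of values of the functions $g_\tau$ at the $n_m$ places above $z=0$ has rank at least $n_m/Q^r$.
\end{lemma}

\begin{proof}
Let $U\subset\Gamma_m$ be the group of automorphisms congruent to the identity modulo $T$. It is a $p$-group containing $\zeta$, and its index is $|\mathrm{GL}_r(\F_\ell)|\le Q^r$. As $\tau$ runs through $U$, the tuple $(\tau(\lambda_i))_i$ runs once through $\prod_i(\lambda_i+\Lambda_{m-1})$.

The coset $\lambda_i+\Lambda_{m-1}$ is the set of roots of $\phi^{m-1}(X)-y_i$, where $y_i=\phi^{m-1}(\lambda_i)$ is a nonzero element of $\Lambda_1$. This polynomial has constant term $-y_i$ and linear coefficient $1$. So the reciprocals of its roots add up to $1/y_i$, and
\begin{equation}\label{eq:trace}
\sum_{\tau\in U}\overline{h_\tau}=\frac1{\overline{y_1}\cdots\overline{y_r}}\ne0 .
\end{equation}
The group algebra of a $p$-group over a field of characteristic $p$ is a local ring, whose maximal ideal is the augmentation ideal. By~\eqref{eq:trace}, the element $\sum_{\tau\in U}\overline{h_\tau}\,\tau$ is therefore a unit. Up to a permutation of the columns, the matrix of left multiplication by this element is
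\[
M=\big(\overline{h_{\sigma\tau}}\big)_{\sigma,\tau\in U}.
\]
Hence $M$ is invertible.

For $\sigma\in G_m\cap U$, the vector $\big(\overline{\sigma(g_\tau)}\big)_{\tau\in U}$ is the sum of the rows of $M$ indexed by $\sigma\langle\zeta\rangle$. Different cosets give disjoint sets of rows, so these vectors are linearly independent. Their number is $|G_m\cap U|/s_m\ge n_m/Q^r$.
\end{proof}

\begin{lemma}\label{lem:growth}
We have $n_1\le Q^r$ and $n_{m+1}\le Q^rn_m$. Moreover, $n_m\ge2^{m-3}/(pm)$ for $m\ge2$.
\end{lemma}

\begin{proof}
We have $|\Gamma_1|\le Q^r$, the restriction map $\Gamma_{m+1}\to\Gamma_m$ has kernel of order $Q^r$, and $s_{m+1}\ge s_m$. This gives the upper bounds.

For the lower bound, take a valuation $\nu$ of the separable closure of $K$ with $\nu(z)=-1$. The Newton polygon of $\phi(X)/X$ shows that some $\mu_1\in\Lambda_1$ has $\nu(\mu_1)=-1/(Q-L)$. If $-1\le\nu(y)<1/(L-1)$, then the first side of the Newton polygon of $\phi(X)-y$ joins $(0,\nu(y))$ to $(L,-1)$. So this polynomial has a root of valuation $(\nu(y)+1)/L$, a number in $[0,1/(L-1))$.

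Inductively we obtain $\mu_i\in\Lambda_i$ with $\nu(\mu_{i+1})=(\nu(\mu_i)+1)/L$. Thus
\[
0<\nu(\mu_m)-\nu(\mu_{m-1})=\frac{\nu(\mu_2)-\nu(\mu_1)}{L^{m-2}}\le\frac2{L^{m-2}} .
\]
The pole of $z$ therefore has ramification index at least $L^{m-2}/2\ge2^{m-3}$ in $F_m$. Now divide by $s_m\le pm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Take the least $m$ with $n_m\ge Q^rk$, and let $E=E_m$. By Lemma~\ref{lem:growth}, we have $n_m\le Q^{2r}k$ and $m=O(\log(2k))$. Part (i) was shown above. By Lemma~\ref{lem:rank}, after a suitable numbering of the places, some $\F_Q$-linear combinations of the $g_\tau$ satisfy (ii).

It remains to prove (iii). We carry out the following computation for $m=1,2,\dots$ until $n_m\ge Q^rk$. The field $\F_{Q^{s_m}}$ and the group $\Gamma_m$ have size polynomial in $k$. By enumeration we find the module $\overline{\Lambda_m}\subset\F_{Q^{s_m}}$, a basis of it, and all the residues $\overline{h_\tau}$. In view of~\eqref{eq:h}, everything then reduces to linear algebra, provided that we can identify the subgroup $G_m$ of $\Gamma_m$.

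For this we use the classical resolvent. With indeterminates $Y_1,\dots,Y_r$, put
\[
\xi_\tau=\sum_{i=1}^rY_i\,\tau(\lambda_i),\qquad
\Psi=\prod_{\tau\in\Gamma_m}(X-\xi_\tau).
\]
The polynomial $\Psi$ is invariant under $G_m$. By Lemma~\ref{lem:recip}, it lies in $\F_Q[z,Y_1,\dots,Y_r,X]$ and has degree at most $|\Gamma_m|$ in each variable. We compute it by Hensel lifting the roots of $\phi^m$ to $\F_{Q^{s_m}}[[z]]$ modulo $z^{|\Gamma_m|+1}$.

Polynomials in a fixed number of variables over a fixed finite field can be factored deterministically in time polynomial in their degree~\cite{Len85}. The irreducible factor of $\Psi$ with root $\xi_1$ is $\prod_{\sigma\in G_m}(X-\xi_\sigma)$. The reductions $\overline{\xi_\tau}$ are distinct. So by setting $z=0$ we recognize this factor and read off $G_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
Take $r=t+1$, and take a power $\ell$ of $p$ with $2t(t+1)\ell^{-1/t}\le\theta$. Let $A$ be the code generated by the matrix in Theorem~\ref{thm:tower}. Let $c$ be a nonzero vector in $A[i_1,\dots,i_j]$, where $1\le j\le t$; the case $j=0$ is trivial.

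Only the residues of $i_1,\dots,i_j$ modulo $e$ matter. Among at most $t$ points on a cycle of length $e$, some gap has length at least $e/t$. Hence there is an $i\ge0$ such that $i+i_1,\dots,i+i_j$ are all congruent to integers in $[0,e-e/t]$. The vector $c^{p^i}$ has the same zeros as $c$. It is the vector of values of a function of slope at most
\[
t\,Q^{1-1/t}\cdot\frac r{L-1}
=\frac{t(t+1)\,\ell^{\,t-1/t}}{\ell^t-1}\le\theta .
\]
Lemma~\ref{lem:zeros} completes the proof.
\end{proof}

\section{Product Systems of Equations}\label{sec:product}

\begin{definition}
A \emph{product system of size $k$} over $\F_p$ is a system
\[
M_1x+M_2y+M_3v=\mathbf{s},\qquad v_i=x_iy_i\quad(1\le i\le k)
\]
in the unknowns $x,y,v\in\F_p^k$. The matrices $M_1,M_2,M_3$ and the vector $\mathbf{s}$ are arbitrary.
\end{definition}

Thus the size counts only the multiplications, and the linear equations may be dense. The next theorem converts such a system into a code of length $O(k)$.

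\begin{theorem}\label{thm:system}
Fix a prime $p$ and a real number $1\le\gamma<2$. There is a deterministic polynomial-time algorithm that, given a product system of size $k$ over $\F_p$, outputs a linear code $C\subset\F_p^N$ with $N=O(k)$, an integer $d=\Theta(N)$ and a linear form $\mass:C\to\F_p$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] If the system has a solution, then some $c\in C$ has $\mass(c)=1$ and $\wt(c)=d$.
\item[{\rm (ii)}] From any nonzero $c\in C$ with $\wt(c)\le\gamma d$, a solution can be computed in polynomial time.
\item[{\rm (iii)}] If $p=2$, the same holds for any $c\in C$ with $\mass(c)=1$ and $\wt(c)\le\frac32\gamma d$.
\end{enumerate}
The implied constants depend only on $p$ and $\gamma$.
\end{theorem}

We first describe how a single symbol is encoded. Let $V$ be a finite-dimensional $\F_p$-vector space with dual $V^*$, and let $w:V\to\F_p$ be a function. If $g$ is a function on $V$ with values in an extension of $\F_p$, write $\ip wg=\sum_{x\in V}w(x)g(x)$. For $\ba=(\alpha_1,\dots,\alpha_j)\in(V^*)^j$ and $b\in\F_p^j$, put
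\begin{equation}\label{eq:cell}
w(\ba,b)=\sum_{x:\ \ba(x)=b}w(x)
=\sum_{x\in V}w(x)\prod_{i=1}^j\Big(1-(\alpha_i(x)-b_i)^{p-1}\Big).
\end{equation}
Let $S_w(\ba)$ be the number of $b$ with $w(\ba,b)\ne0$. Let $\omega_j(w)$ be the average of $S_w(\ba)$ over $(V^*)^j$.

Adding forms to a tuple refines the partition of $V$, so it cannot decrease $S_w$. In particular $\omega_j(w)$ is nondecreasing in $j$. If $w$ is supported on one point, then $\omega_j(w)=1$ for all $j$.

\begin{definition}
The function $w$ is \emph{multiplicative} if $\ip w1\ne0$ and
\begin{equation}\label{eq:mult}
\ip w1\,\ip w{\alpha\beta}=\ip w\alpha\,\ip w\beta\qquad\text{for all }\alpha,\beta\in V^* .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:local}
For every prime $p$ and every $0<\eta<1$ there is an integer $u\ge2$, independent of $V$, with the following property. If $w$ is not multiplicative and $\omega_u(w)>0$, then
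\[
\omega_u(w)\ge2(1-\eta).
\]
If moreover $p=2$ and $\ip w1=1$, then $\omega_u(w)\ge3(1-\eta)$.
\end{proposition}

We will use the minimum distance of generalized Reed-Muller codes~\cite{KLP68}: a nonzero function on an $\F_p$-vector space that is given by a polynomial of degree at most $j(p-1)$ is nonzero on at least a fraction $p^{-j}$ of the space. The following lemma iterates the argument of Austrin and Khot~\cite{AK14} for symmetric matrices with zero diagonal.

\begin{lemma}\label{lem:top}
Let $j\ge2$. If $\omega_{j-1}(w)=0$ and $\omega_j(w)>0$, then $\omega_j(w)\ge(1+1/p)^{\lfloor j/2\rfloor}$.
\end{lemma}

\begin{proof}
Let $H=V^*\times\F_p$. For $h=(\alpha,b)\in H$, let $\chi_h$ be the indicator function of $\{x:\alpha(x)=b\}$. Let $C_0\subset\F_p^H$ be the code of polynomial functions of degree at most $p-1$ on $H$. Its relative distance is at least $1/p$. Let $C_1\subset\F_p^{H\times H}$ be the code of symmetric matrices with zero diagonal whose rows lie in $C_0$.

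A symmetric matrix of rank one has a nonzero diagonal entry. So a nonzero matrix in $C_1$ has two independent rows. Each position in their joint support is nonzero in exactly $p^2-p$ of their $p^2-1$ nonzero linear combinations. Hence the joint support has size at least $(1+1/p)|H|/p$. Each of the corresponding columns has weight at least $|H|/p$. So $C_1$ has relative distance at least $(1+1/p)p^{-2}$.

Now consider the nonzero array
\[
\Phi(h_1,\dots,h_j)=\ip w{\chi_{h_1}\cdots\chi_{h_j}},
\]
whose relative weight is $p^{-j}\omega_j(w)$. It is symmetric, and by~\eqref{eq:cell} it lies in $C_0$ as a function of each argument. It vanishes when two arguments coincide, because $\chi_h^2=\chi_h$ and $\omega_{j-1}(w)=0$. Group the arguments in pairs. We see that $\Phi$ lies in the tensor product of $\lfloor j/2\rfloor$ copies of $C_1$ and, if $j$ is odd, one copy of $C_0$. Relative distances multiply under tensor products, and the claim follows.
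\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Put $j_0=2p$, so that $(1+1/p)^{j_0/2}\ge2$. Choose $I\ge1$ with $(1-p^{-2j_0})^I\le\eta$, and let $u=Ij_0$.

Suppose first that $S_w(\ba)\ge2$ for some $j_0$-tuple $\ba$. Then, for some $b\ne b'$, the function $\ba\mapsto w(\ba,b)\,w(\ba,b')$ is nonzero. By~\eqref{eq:cell} it has degree at most $2j_0(p-1)$. So a random $j_0$-tuple has $S_w\ge2$ with probability at least $p^{-2j_0}$. A random $u$-tuple consists of $I$ independent $j_0$-tuples, so it has $S_w\ge2$ with probability at least $1-\eta$. If $p=2$ and $\ip w1=1$, then $S_w$ is always odd, and $S_w\ge2$ implies $S_w\ge3$. Both claims follow in this case.

Otherwise $S_w\le1$ on all $j_0$-tuples, and hence on all pairs $(\alpha,\beta)$. For such a pair, choose $b=(b_1,b_2)$ so that $w((\alpha,\beta),b')=0$ for all $b'\ne b$. Both sides of~\eqref{eq:mult} then equal $\ip w1^2b_1b_2$. Since $w$ is not multiplicative, we must have $\ip w1=0$. For each $j_0$-tuple $\ba$, the values $w(\ba,b)$ add up to zero and at most one of them is nonzero. So $\omega_{j_0}(w)=0$.

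Let $j$ be the least index with $\omega_j(w)>0$. Then $j_0<j\le u$, and Lemma~\ref{lem:top} gives $\omega_u(w)\ge\omega_j(w)\ge2$.
\end{proof}

From now on $V=\F_Q$, regarded as a vector space over $\F_p$. A \emph{Frobenius monomial of length $j$} is a function $x\mapsto x^{p^{i_1}}\cdots x^{p^{i_j}}$ on $V$; the one of length $0$ is the constant $1$.

\begin{lemma}\label{lem:frob}
\begin{enumerate}
\item[{\rm (i)}] We have $\omega_u(w)>0$ if and only if $\ip w\mu\ne0$ for some Frobenius monomial $\mu$ of length at most $u(p-1)$.
\item[{\rm (ii)}] Condition~\eqref{eq:mult} holds if and only if
$\ip w1\ip w{x^{p^j}x^{p^{j'}}}=\ip w{x^{p^j}}\ip w{x^{p^{j'}}}$ for all $j,j'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The forms in $V^*$ and the maps $x\mapsto x^{p^j}$ have the same $\F_Q$-span, namely the space of all $\F_p$-linear maps $V\to\F_Q$. This gives (ii) by bilinearity.

For (i), it now suffices to show that the indicator functions of the sets $\{x:\ba(x)=b\}$, with $\ba\in(V^*)^u$, span the polynomial functions $V\to\F_p$ of degree at most $u(p-1)$. By~\eqref{eq:cell} they have at most this degree. Conversely, a monomial of degree at most $u(p-1)$ is a product of $u$ monomials of degree less than $p$. By polarization, each of these is a linear combination of powers of linear forms. So the monomial is a linear combination of functions that each depend on only $u$ linear forms. Every such function is a combination of the indicator functions above.
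\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Choose $0<\eta<1$ with $2(1-\eta)^2>\gamma$. Take $u$ from Proposition~\ref{prop:local}, and put $t=u(p-1)\ge2$. Let $A\subset\F_Q^n$ be the $(t,\eta)$-good code of Theorem~\ref{thm:codes} for the given $k$. These choices are not circular, because $u$ does not depend on $Q$.

\emph{The encoding.} For a function $W:A\to\F_p$, define $W_1,\dots,W_n:\F_Q\to\F_p$ by
\[
W_i(x)=\sum_{a\in A:\ a_i=x}W(a),
\]
and put
\[
\Enc(W)=\big(W_i(\ba,b)\big)_{1\le i\le n,\ \ba\in(V^*)^u,\ b\in\F_p^u}.
\]
This is a linear map into $\F_p^N$, where $N=nQ^up^u=O(k)$. Let $D$ be its image, and let $d=nQ^u$. Then
\begin{equation}\label{eq:weight}
\wt(\Enc(W))=\frac dn\sum_{i=1}^n\omega_u(W_i).
\end{equation}

The code $D$ is spanned by the words $\Enc(\delta_a)$, where $\delta_a$ is the indicator function of $a\in A$. By~\eqref{eq:cell}, the entries of $\Enc(\delta_a)$ are polynomials of degree at most $t$ in the $ek$ coordinates of $a$ with respect to an $\F_p$-basis of $A$. A polynomial function of degree at most $t$ that vanishes at all points with at most $t$ nonzero coordinates vanishes identically. So these points already give a spanning set of $D$. There are polynomially many of them, and we can compute a basis of $D$.

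\emph{The code.} Fix two linearly independent forms $\alpha,\beta\in V^*$. For $c=\Enc(W)$ and $1\le i\le k$, put
\[
\mass(c)=\sum_{a\in A}W(a),\quad
x_i(c)=\ip{W_i}\alpha,\quad y_i(c)=\ip{W_i}\beta,\quad v_i(c)=\ip{W_i}{\alpha\beta}.
\]
Note that $\mass(c)=\ip{W_i}1$ for every $i\le n$. All these quantities are explicit linear combinations of the entries of $c$ indexed by $\ba=(\alpha,\beta,0,\dots,0)$. Define
\[
C=\big\{c\in D:\ M_1x(c)+M_2y(c)+M_3v(c)=\mass(c)\,\mathbf{s}\big\}.
\]

\emph{Proof of (i).} Let $(x,y,v)$ be a solution. The first $k$ coordinates of a word of $A$ can be chosen freely, so some $a\in A$ has $\alpha(a_i)=x_i$ and $\beta(a_i)=y_i$ for all $i\le k$. Then $\Enc(\delta_a)$ lies in $C$ and has mass $1$. By~\eqref{eq:weight} it has weight $d$.

\emph{Proof of (ii) and (iii).} Let $c=\Enc(W)$ be a nonzero word of $C$. Suppose first that $\mass(c)=0$. Then no $W_i$ is multiplicative. Since $c\ne0$, Lemma~\ref{lem:frob}(i) gives a Frobenius monomial $\mu$ of length at most $t$ for which the vector
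\[
\big(\ip{W_i}\mu\big)_{i\le n}=\sum_{a\in A}W(a)\,\mu(a)
\]
is nonzero. Here $\mu$ is applied coordinatewise. This vector lies in a twisted product of $A$ with at most $t$ factors, so it has at least $(1-\eta)n$ nonzero coordinates. At each of them $\omega_u(W_i)>0$, again by Lemma~\ref{lem:frob}(i). Proposition~\ref{prop:local} and~\eqref{eq:weight} give
\[
\wt(c)\ge2(1-\eta)^2d>\gamma d .
\]

Suppose next that $\mass(c)\ne0$ and that some $W_i$ is not multiplicative. By Lemma~\ref{lem:frob}(ii), there are $j,j'$ for which the vector
\[
\mass(c)\sum_{a\in A}W(a)\,a^{p^j}*a^{p^{j'}}
-\Big(\sum_{a\in A}W(a)\,a^{p^j}\Big)*\Big(\sum_{a\in A}W(a)\,a^{p^{j'}}\Big)
\]
is nonzero. It lies in $A[j,j']$. Hence at least $(1-\eta)n$ of the functions $W_i$ are not multiplicative. All of them have $\omega_u(W_i)>0$, because $\ip{W_i}1\ne0$. So again $\wt(c)>\gamma d$. If $p=2$, the second part of Proposition~\ref{prop:local} gives $\wt(c)\ge3(1-\eta)^2d>\frac32\gamma d$.

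Thus, under the hypothesis of (ii) or of (iii), we have $\mass(c)\ne0$ and every $W_i$ is multiplicative. In particular $\mass(c)\,v_i(c)=x_i(c)\,y_i(c)$ for all $i\le k$. Therefore $\mass(c)^{-1}\big(x(c),y(c),v(c)\big)$ solves the system.
\end{proof}

\section{Application 1: Exponential Hardness of the Minimum Distance}\label{sec:mdp}

Our first application is the lower bound announced in the introduction. To pass from prime fields to arbitrary finite fields we use a standard observation.

\begin{lemma}\label{lem:extend}
Let $C\subset\F_p^N$ be a linear code and let $q$ be a power of $p$. The $\F_q$-span of $C$ has the same minimum distance as $C$.
\end{lemma}

\begin{proof}
Fix a basis $b_1=1,b_2,\dots$ of $\F_q$ over $\F_p$. Each word of the span can be written as $\sum_jb_jc_j$ with $c_j\in C$, and its support is the union of the supports of the $c_j$.
\end{proof}

\begin{theorem}\label{thm:mdp}
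Fix a prime power $q$ and a real number $1\le\gamma<2$. There is a deterministic polynomial-time many-one reduction from 3SAT with $m$ clauses to $\gamma$-$\mathrm{GapMDP}_q$ for codes of length $O(m)$. Consequently, ETH implies that for some $\delta>0$ no deterministic algorithm solves $\gamma$-$\mathrm{GapMDP}_q$ in time $O(2^{\delta N})$ on codes of length $N$.
\end{theorem}

\begin{proof}
Let $p$ be the characteristic of $\F_q$. We may assume that the formula has at most $3m$ variables. For each variable $X$, impose $X\cdot X=X$. For each clause with literals $l_1,l_2,l_3$, written as $X$ or $1-X$, introduce an unknown $Y$ and impose
\[
(1-l_1)\cdot(1-l_2)=Y,\qquad Y\cdot(1-l_3)=0 .
\]
Give each of these products its own triple $(x_i,y_i,v_i)$, and express the identifications among the triples by linear equations. We obtain a product system over $\F_p$ of size at most $5m$, which is solvable exactly when the formula is satisfiable.

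Apply Theorem~\ref{thm:system}. If the formula is satisfiable, then $d(C)\le d$. If it is not, then $d(C)>\gamma d$. By Lemma~\ref{lem:extend} the same holds for the $\F_q$-span of $C$.
\end{proof}

The dimension of a code is at most its length, so the bound also holds in terms of the dimension. Since $d=\Theta(N)$, the case $\gamma=3/2$ gives an additive version as well.

\begin{corollary}
Assume ETH. For every $q$ there are $\epsilon,\delta>0$ such that no deterministic algorithm running in time $O(2^{\delta N})$ estimates the relative distance $d(C)/N$ of a linear code $C\subset\F_q^N$ to within $\epsilon$.
\end{corollary}

\begin{remark}\label{rem:two}
\begin{itemize}
\item[(i)] The reduction may output the zero code. To avoid this, take the direct sum with a repetition code of length $2d$.
\item[(ii)] The factor $2$ is a natural limit of our argument. The difference $\Enc(\delta_a)-\Enc(\delta_{a'})$ has weight at most $2d$, and it can lie in $C$ although the system has no solution. The $j$-th tensor power of $C$ gives every factor below $2^j$, but in length $O(m^j)$. We leave open whether ETH implies a lower bound $2^{\Omega(N)}$ for every constant factor.
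\end{itemize}
\end{remark}

\section{Application 2: Exact Decoding Versus Approximate Distance}\label{sec:exact}

The reduction from 3SAT uses only sparse linear equations. As Theorem~\ref{thm:system} allows dense ones, it also applies to problems about arbitrary codes. The \emph{decoding problem} over $\F_q$ in length $n$ asks, given a matrix $H$ with $n$ columns, a vector $\mathbf{s}$ and an integer $w$, whether some $\mathbf{e}\in\F_q^n$ satisfies $H\mathbf{e}=\mathbf{s}$ and $\wt(\mathbf{e})\le w$.

\begin{theorem}\label{thm:exact}
Fix a prime power $q$ and a real number $1\le\gamma<2$. There is a deterministic polynomial-time many-one reduction from the decoding problem over $\F_q$ in length $n$ to $\gamma$-$\mathrm{GapMDP}_q$ in length $O(n)$. A valid error vector $\mathbf{e}$ can be computed in polynomial time from any nonzero codeword of weight at most $\gamma d$.
\end{theorem}

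\begin{proof}
Write each entry of $\mathbf{e}$ in coordinates $e_{ij}$ over $\F_p$. The equation $H\mathbf{e}=\mathbf{s}$ is linear in these coordinates. The bit
\[
1-\prod_j\big(1-e_{ij}^{\,p-1}\big)
\]
tells whether the $i$-th entry is nonzero, and it is computed with $O(1)$ multiplications.

A binary tree of adders sums these $n$ bits with $O\big(\sum_{j\ge1}jn2^{-j}\big)=O(n)$ Boolean gates. Comparing the sum with $w$ takes $O(\log n)$ more. We may assume that all gates are NAND gates, and each of these is computed over $\F_p$ as $1-xy$. So the instance is equivalent to a product system of size $O(n)$. Now apply Theorem~\ref{thm:system} and the decomposition in the proof of Lemma~\ref{lem:extend}.
\end{proof}

Call a problem about codes \emph{subexponential} if, for every $\delta>0$, it can be solved in time $O(2^{\delta n})$ on codes of length $n$.

\begin{corollary}
Fix $q$ and $1\le\gamma<2$. If one of the following problems over $\F_q$ is subexponential, then all of them are:
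\begin{enumerate}
\item[{\rm (i)}] $\gamma$-$\mathrm{GapMDP}_q$;
\item[{\rm (ii)}] the decoding problem;
\item[{\rm (iii)}] computing the minimum distance exactly.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:exact}, an algorithm for (i) gives one for (ii). An algorithm for (ii) finds, for each coordinate, the least weight of a codeword having the entry $1$ there. The smallest of these $n$ numbers is the minimum distance, which solves (iii). An algorithm for (iii) clearly solves (i).
\end{proof}

\section{Application 3: The Nearest Codeword Problem}\label{sec:ncp}

The problem $\gamma$-$\mathrm{GapNCP}_q$ asks, given an affine subspace of $\F_q^N$ and an integer $d$, whether the least weight of a vector in the subspace is at most $d$ or larger than $\gamma d$. Its exponential hardness under ETH, for a constant factor, is due to~\cite{BHIRW24}. Our construction yields the following explicit factors.

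\begin{theorem}
Fix $q$. Let $1\le\gamma<3$ if $q$ is even, and let $1\le\gamma<2$ if $q$ is odd. Then 3SAT with $m$ clauses reduces in deterministic polynomial time to $\gamma$-$\mathrm{GapNCP}_q$ in length $O(m)$. So does the decoding problem over $\F_q$ in length $m$.
\end{theorem}

\begin{proof}
Form the product system from the proof of Theorem~\ref{thm:mdp} or of Theorem~\ref{thm:exact}. Apply Theorem~\ref{thm:system} with the factor $\gamma$ if $q$ is odd, and with $\max\{1,2\gamma/3\}$ if $q$ is even. If the form $\mass$ vanishes on $C$, the system has no solution by part (i), and we output a fixed negative instance.

Otherwise, extend $\mass$ linearly to the $\F_q$-span of $C$, and output $d$ together with the affine subspace of words of mass $1$. If the system is solvable, this subspace contains a word of weight $d$. Conversely, suppose it contains a word of weight at most $\gamma d$. Write this word as $\sum_jb_jc_j$, as in Lemma~\ref{lem:extend}. Then $c_1\in C$ has mass $1$ and weight at most $\gamma d$. So the system is solvable, by part (ii) or part (iii) of Theorem~\ref{thm:system}.
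\end{proof}

\end{document}
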